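\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\bpm}{\begin{pmatrix}}
\newcommand{\epm}{\end{pmatrix}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\meas}{meas}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Discrete horocycles along algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which algebraic relations among $a_1,\dots,a_k$ modulo $q$ allow the points $(a_j+i)/q$ to equidistribute jointly on the modular surface, when $q$ runs through the powers of a fixed prime. For nonconstant coordinates, the only obstruction is a M\"obius transformation over $\Q$ linking two of them. This answers a question of Blomer and Michel for such moduli. The case of prime moduli remains open.
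\end{abstract}

\maketitle

\section{Introduction}
The points $(a+i)/q$, with $a$ running modulo $q$, form a discrete low-lying horocycle, and they equidistribute on the modular surface as $q\to\infty$. Suppose that we take several such points, with numerators tied together by algebraic equations modulo $q$. If two numerators are related by a fixed M\"obius transformation over $\Q$, then the corresponding lattices become commensurable, with bounded index, after a fixed linear change of variables. Joint equidistribution then fails. One expects any other relation to leave no trace in the limit.

Blomer and Michel \cite{BM} studied the relation $a_2\equiv ba_1$ for prime $q$. In \cite[Remark 1.9]{BM} they ask whether joint equidistribution holds for tuples related by more general algebraic equations. As reported there, Einsiedler, Lindenstrauss, and Michel treated the pairs $(a^k,ba^l)$ with $1\le k<l$ and $q$ prime, using the joinings theorem of \cite{EL}. That argument needs a torus preserving the relation, and a curve such as $a_2=a_1^3+a_1$ has no symmetry of this kind.

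The purpose of this paper is to answer the question when $q$ runs through the powers of a fixed prime $p$. Theorem \ref{thm:variety} gives a necessary and sufficient condition for joint equidistribution along a smooth variety, with any number of coordinates. Theorem \ref{thm:poly} treats polynomial curves $(P_1(a),\dots,P_k(a))$. There the modulus need only be divisible by a growing power of $p$ and have boundedly many distinct prime factors. The author does not know of an earlier result on this question for curves without a torus symmetry. Our method says nothing about prime moduli, and it gives no rate of convergence.

Both theorems come from a statement about $p$-adic analytic curves, which is proved in Section \ref{section:analytic}. At a small scale a curve resembles its tangent line, so after a suitable twist every limit measure is invariant under a $p$-adic unipotent group. This twist is due to Shah \cite{Shah} in the real setting, and L.~Yang \cite{Yang} has studied real curves in products. The use of $p$-adic Ratner theory to prove independence in products of modular curves goes back to Vatsal \cite{Vatsal} and Cornut--Vatsal \cite{CV}. What remains is to show that no mass collects on the translates of Hecke correspondences. We do this in Section \ref{section:counting} by a direct count, in the spirit of the linearization method of Dani and Margulis \cite{DM}.

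In Section \ref{section:consequences}, we record consequences for small solutions of congruences and for sums of Fourier coefficients of cusp forms.

\section{Definitions}
\subsection{Discrete horocycles}
Let $G=\PGL_2$, $\Gamma=G(\Z)$, and $X=\Gamma\backslash G(\R)\cong\SL_2(\Z)\backslash\SL_2(\R)$, with invariant probability measure $m_X$. The map $\Gamma g\mapsto\Z^2g$ identifies $X$ with the space of lattices in $\R^2$ up to scaling. For $a\in\Z/q\Z$, put
\[
x_q(a)=\Gamma\bpm 1&a\\0&q\epm .
\]
This point lies over $(a+i)/q$, and its lattice is
\[
L_q(a)=\{(u,v)\in\Z^2: v\equiv au \pmod q\}.
\]
The \emph{height} $\hgt(x)$ of a lattice is its covolume divided by the squared length of a shortest nonzero vector. We have $\hgt(x)\gg1$, and the sets $\{\hgt\le Y\}$ are compact.

\subsection{The $p$-adic extension}
The prime $p$ is fixed throughout, and all implied constants may depend on it. We write $|\cdot|$ for the absolute value on $\Q_p$ when the argument is $p$-adic, and $\meas$ for the Haar measure with $\meas(\Z_p)=1$. Let
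\[
\GG=G(\R)\times G(\Q_p),\qquad \Lambda=G(\Z[1/p]),\qquad K=G(\Z_p),\qquad X_p=\Lambda\backslash\GG .
\]
Here $G(\Q)$ is embedded diagonally, and the components of $g\in\GG$ are $g_\infty$ and $g_p$. Since $G(\Q_p)=\Lambda K$, there is a proper map $\pi:X_p\to X$ given by $\pi(\Lambda(g,\kappa))=\Gamma g$ for $\kappa\in K$. We set $\hgt(z)=\hgt(\pi(z))$.

Let $\GG^+$ be the image of $\SL_2(\R)\times\SL_2(\Q_p)$ in $\GG$. It is open, normal, and of finite index, and it has no proper subgroup of finite index. A $\GG^+$-invariant probability measure on $X_p$ is absolutely continuous with respect to Haar measure. A $(\GG^+)^k$-invariant probability measure on $X_p^k$ projects to $m_X^k$, because $\SL_2(\R)$ is transitive on $X$.

We use the following elements of $G(\Q_p)\subset\GG$:
\[
\uu(s)=\bpm1&s\\0&1\epm,\qquad \dd(t)=\bpm t&0\\0&1\epm,\qquad A_n(y)=\uu(y)\dd(p^n).
\]
The group $G(\Q_p)$ acts on $\mathbb P^1(\Q_p)$ by M\"obius transformations.

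\begin{lemma}\label{lemma:lift}
Let $q=p^nr$ with $p\nmid r$, and let $a\in\Z$. There is a point $w_r(a)\in X_p$, depending only on $r$ and on $a \bmod r$, such that $\pi(w_r(a))=x_r(a)$ and
\[
\pi\big(w_r(a)A_n(-y)\big)=x_q(a)
\]
for all $y\in\Z_p$ with $y\equiv a\pmod{p^n}$. For $r=1$ it is the identity coset.
\end{lemma}
\begin{proof}
Let $a_0$ be the least nonnegative residue of $a$ modulo $r$. Put $h=(\begin{smallmatrix}1&a_0\\0&r\end{smallmatrix})$, $H=(\begin{smallmatrix}1&a\\0&q\end{smallmatrix})$, and $w_r(a)=\Lambda(h,h)$. The first formula holds since $h\in K$. We have $Hh^{-1}\in\Lambda$, so also $w_r(a)=\Lambda(H,H)$. The second formula now follows from
\[
HA_n(-y)=p^n\bpm1&(a-y)p^{-n}\\0&r\epm\in K.\qedhere
\]
\end{proof}

\section{Preliminary results}
\subsection{Heights}
\begin{lemma}\label{lemma:height}
Let $Y\ge1$.
\begin{enumerate}
\item The number of $a\bmod r$ with $\hgt(x_r(a))>Y$ is $O(rY^{-1}\sum_{e\mid r}e^{-1})$.
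\item Uniformly for $w$ in a compact subset of $X_p$ and $\nu\ge0$, we have
\[
\meas\{y\in\Z_p:\hgt(wA_\nu(y))>Y\}\ll Y^{-1}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
A vector $(u,v)$ with $\gcd(u,v,r)=e$ lies in $L_r(a)$ for at most $e$ residues $a$. There are $O(r/(Ye^2))$ nonzero vectors in $e\Z^2$ of squared length less than $r/Y$. Summing over $e$ gives (1).

For (2), write $w=\Lambda(g,\kappa)$ with $g$ in a compact set and $\kappa$ represented in $\mathrm{GL}_2(\Z_p)$. The lattice of $\pi(wA_\nu(y))$ is $L_yg$, where $L_y$ is the sublattice of index $p^\nu$ in $\Z^2$ formed by those $v$ for which $v\kappa=(v_1,v_2)$ satisfies $v_1y+v_2\equiv0\pmod{p^\nu}$. A vector divisible by $p^e$ but not by $p^{e+1}$ lies in $L_y$ for a set of $y$ of measure at most $p^{e-\nu}$. There are $O(p^{\nu-2e}/Y)$ such vectors of squared length $O(p^\nu/Y)$, and we sum over $e\ge0$.
\end{proof}

\begin{lemma}\label{lemma:multiplicity}
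Let $\mathcal M=\Lambda M_0\Lambda$ with $M_0\in G(\Q)$, and let $\Omega\subset\GG$ be compact. For all $g,g'\in\GG$,
\[
\#\{M\in\mathcal M: g'^{-1}Mg\in\Omega\}\ll_{\mathcal M,\Omega}\hgt(\Lambda g)^4 .
\]
\end{lemma}
\begin{proof}
Since $M_0$ commensurates $\Lambda$, the set $\mathcal M$ is a finite union of cosets $M'\Lambda$. If $M'\lambda$ and $M'\lambda'$ are both counted, then $g^{-1}\lambda^{-1}\lambda'g\in\Omega^{-1}\Omega$. It therefore suffices to count the $\lambda\in\Lambda$ with $g^{-1}\lambda g\in\Omega^{-1}\Omega$, and this number depends only on $\Lambda g$.

Put $Y=\hgt(\Lambda g)$. By reduction theory we may suppose that $g_p\in K$, and that $g_\infty$ has determinant $\pm1$ and entries $O(Y^{1/2})$. Represent $\lambda$ by a primitive integer matrix. Its determinant is $\pm p^e$, and the condition at $p$ bounds $e$. The condition at $\infty$ then shows that its entries are $O(Y)$.
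\end{proof}

\subsection{A single horocycle}
The next lemma is a standard case of the thickening argument of Margulis.
\begin{lemma}\label{lemma:single}
Let $g_n\to g$ in $\GG$, and let $y$ be uniformly distributed in a ball $I\subset\Z_p$. Every weak-$*$ limit of the laws of $\Lambda g_nA_n(y)$, as $n\to\infty$, is a $\GG^+$-invariant probability measure.
\end{lemma}
\begin{proof}
Let $F\in C_c(X_p)$, and let $F^+$ be the function obtained by averaging $F$ over each of the finitely many open $\GG^+$-orbits. Since $F^+(\Lambda g_nA_n(y))$ does not depend on $y$, it is enough to show that the mean of $F_0=F-F^+$ along our orbit tends to $0$.

As $\SL_2(\Z[1/p])$ is dense in $\SL_2(\R)$, every $\SL_2(\Q_p)$-invariant vector in $L^2(X_p)$ is $\GG^+$-invariant, and so is orthogonal to $F_0$. By the Howe--Moore theorem \cite{HM}, the translates $F_0(\,\cdot\,\dd(p^n))$ tend weakly to $0$.

Let $V$ be a small neighborhood of the identity in the product of $G(\R)$ with the lower triangular subgroup of $G(\Q_p)$. The sets $\dd(p^n)^{-1}V\dd(p^n)$, $n\ge0$, are uniformly small. Hence, up to an error that tends to $0$ with $V$ uniformly in $n$, the mean in question equals the mean of $F_0(\Lambda g_nh\,\dd(p^n))$ over $h$ in the open set $\uu(I)V$. This is the inner product of $F_0(\,\cdot\,\dd(p^n))$ with a sequence that converges in $L^2(X_p)$, so it tends to $0$.
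\end{proof}

\subsection{Results from \cite{Tomanov}}
Let $U=\{(\uu(s),\dots,\uu(s)):s\in\Q_p\}\subset\GG^k$. We need the measure classification of Ratner \cite{Ratner} and Margulis--Tomanov \cite{MT}, in the arithmetic form given by Tomanov. We quote it only for our group.

\begin{theorem}[\cite{Tomanov}, Theorem 2]\label{thm:ratner}
Let $\mu$ be a $U$-invariant ergodic probability measure on $X_p^k$. Then there are a connected $\Q$-subgroup $L$ of $G^k$, a finite index subgroup $L'$ of $L(\R)\times L(\Q_p)$, and an element $g\in\GG^k$ with the following properties. The group $g^{-1}L'g$ contains $U$ and preserves $\mu$, and $\mu$ is concentrated on $\Lambda^kL'g$.
\end{theorem}

Define the Borel sets
\[
\Sigma_0=\{\Lambda g: g_p\infty\in\mathbb P^1(\Q)\}\subset X_p,\qquad
\Sigma=\{(\Lambda g,\Lambda g'): g'_p\infty\in G(\Q)g_p\infty\}\subset X_p^2 .
\]

\begin{prop}\label{prop:joining}
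Let $\mu$ be a $U$-invariant probability measure on $X_p^k$. Suppose that its projection to each coordinate is $\GG^+$-invariant, and that its projection to each pair of distinct coordinates gives measure zero to $\Sigma$. Then $\mu$ is $(\GG^+)^k$-invariant.
\end{prop}
\begin{proof}
The set $\Sigma_0$ has Haar measure zero. So almost every ergodic component of $\mu$ gives measure zero to $\Sigma_0$ in each coordinate, and to $\Sigma$ in each pair of coordinates. Fix such a component, and let $L$, $L'$, and $g=(g_1,\dots,g_k)$ be as in Theorem \ref{thm:ratner}.

The projection $L_j$ of $L$ to the $j$-th factor contains the unipotent elements $g_{j,p}\uu(s)g_{j,p}^{-1}$. Suppose $L_j\ne G$. Then $L_j$ is solvable, and its unipotent radical is nontrivial and defined over $\Q$. The unique fixed point $g_{j,p}\infty$ of this radical is rational, and it is fixed by $L_j$. Thus the $j$-th coordinate of the whole orbit lies in $\Sigma_0$, which is excluded. Hence $L_j=G$ for all $j$.

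Next suppose $L\ne G^k$. Since $G$ is simple and adjoint, Goursat's lemma gives $j\ne l$ such that the projection of $L$ to these two factors is the graph of a $\Q$-automorphism of $G$. Every such automorphism is conjugation by some $M\in G(\Q)$. Comparing the fixed points of the unipotent elements, we obtain $g_{l,p}\infty=Mg_{j,p}\infty$. This relation persists when $g$ is multiplied on the left by an element of $L'$. So the pair of coordinates $(j,l)$ lies in $\Sigma$ along the whole orbit, which is also excluded.

Therefore $L=G^k$, and $L'$ contains the normal subgroup $(\GG^+)^k$.
\end{proof}

\section{Analytic curves}\label{section:analytic}
Our main result is the following.

\begin{theorem}\label{thm:analytic}
Let $D\subset\Z_p$ be nonempty, compact, and open. Let $P_1,\dots,P_k:D\to\Z_p$ be locally analytic, with $P_j'\ne0$ almost everywhere. Let $n$ tend to infinity along any sequence, and let $g_{j,n}\to g_j$ in $\GG$. Suppose that
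\begin{equation}\label{eq:hypothesis}
\meas\{t\in D: g_{l,p}P_l(t)=Mg_{j,p}P_j(t)\}=0\qquad\text{for all } j\ne l \text{ and } M\in G(\Q),
\end{equation}
where the equality is in $\mathbb P^1(\Q_p)$. Then for $t$ uniform in $D$, the law of
\[
\big(\pi(\Lambda g_{j,n}A_n(P_j(t)))\big)_{1\le j\le k}
\]
converges to $m_X^k$.
\end{theorem}

Remarks. Suppose that no $P_l$ agrees with $MP_j$ on a set of positive measure, for $j\neq l$ and $M$ in the larger group $G(\Q_p)$. Then \eqref{eq:hypothesis} holds for every choice of the $g_j$. Passing to convergent subsequences, we see that the convergence is then uniform for base points in a compact subset of $X_p^k$.

The hypothesis \eqref{eq:hypothesis} enters through the next lemma. We write $\phi[y_0,y_1]$ and $\phi[y_0,y_1,y_2]$ for the first and second divided differences of a function $\phi$.

\begin{lemma}\label{lemma:counting}
Let $I\subset\Z_p$ be a ball, and let $\phi:I\to\Z_p$ satisfy
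\begin{equation}\label{eq:divided}
|\phi[y_0,y_1]|=c,\qquad |\phi[y_0,y_1,y_2]|\le C
\end{equation}
for all distinct $y_0,y_1,y_2\in I$, with constants $c,C>0$. Let $g_n\to g$ and $g_n'\to g'$ in $\GG$. Suppose that for each $M\in G(\Q)$, the set of $y\in I$ with $g'_p\phi(y)=Mg_py$ has measure zero. Then for $y$ uniform in $I$, every weak-$*$ limit of the laws of
\[
\big(\Lambda g_nA_n(y),\ \Lambda g_n'A_n(\phi(y))\big)
\]
gives measure zero to $\Sigma$.
\end{lemma}

We postpone the proof to Section \ref{section:counting}.

\begin{proof}[Proof of Theorem \ref{thm:analytic}]
Apart from a set of arbitrarily small measure, $D$ is a finite disjoint union of small balls on which no $P_j'$ vanishes. By the inverse function theorem, we may thus assume that $D$ is a ball with the following properties. Each $P_j$ is given on $D$ by a convergent power series. There are integers $e_j$ with
\[
|P_j(t)-P_j(t')|=p^{-e_j}|t-t'|,\qquad |P_j'(t)|=p^{-e_j}.
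\]
Each $P_j$ maps $D$ onto a ball $I_j$, taking the uniform measure to the uniform measure. Finally, each $\phi=P_l\circ P_j^{-1}$ satisfies \eqref{eq:divided} on $I_j$.

Put $z_{j,n}(t)=\Lambda g_{j,n}A_n(P_j(t))$. By Lemma \ref{lemma:height}, the laws of $(t,z_{1,n}(t),\dots,z_{k,n}(t))$ on $D\times X_p^k$ are tight. Let $\widetilde\mu$ be a subsequential limit, and let $\mu$ be its image under the continuous map
\begin{equation}\label{eq:twist}
(t,z_1,\dots,z_k)\mapsto\big(z_j\,\dd(P_j'(t))\big)_{1\le j\le k}.
\end{equation}
We check that $\mu$ satisfies the hypotheses of Proposition \ref{prop:joining}.

Fix $s\in\Q_p$. For large $n$, the map $t\mapsto t+sp^n$ preserves $D$ and its measure. By Taylor's formula,
\[
A_n(P_j(t+sp^n))\,\dd(P_j'(t+sp^n))=A_n(P_j(t))\,\dd(P_j'(t))\,\uu(s+\varepsilon)\,\dd(1+\varepsilon'),
\]
where $|\varepsilon|,|\varepsilon'|\ll_s p^{-n}$ uniformly in $t$. It follows that $\mu$ is $U$-invariant.

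Lemma \ref{lemma:single} applies with $t$ restricted to any smaller ball in $D$. So the joint law of $(t,z_j)$ under $\widetilde\mu$ is invariant under $\GG^+$ acting on $z_j$. Since $\GG^+$ is normal, the $j$-th projection of $\mu$ is $\GG^+$-invariant.

By Lemma \ref{lemma:counting} and \eqref{eq:hypothesis}, we have $(z_j,z_l)\notin\Sigma$ almost surely under $\widetilde\mu$, for $j\ne l$. Diagonal matrices fix $\infty$, so this remains true after the twist \eqref{eq:twist}.

Proposition \ref{prop:joining} now shows that $\mu$ is $(\GG^+)^k$-invariant. By normality, so is its translate by $(\dd(p^{-e_j}))_j$, and this translate projects to $m_X^k$. On the other hand, $\dd(P_j'(t))\dd(p^{-e_j})\in K$, so the same projection is the law of $(\pi(z_j))_j$ under $\widetilde\mu$. This holds for every subsequential limit, which proves the theorem.
\end{proof}

\section{Algebraic relations}
\subsection{Smooth varieties}
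\begin{theorem}\label{thm:variety}
Let $V$ be a smooth locally closed subscheme of $\mathbb A^k$ over $\Z_p$, with coordinates $T_1,\dots,T_k$. Suppose that its generic fiber is irreducible, and that $V(\mathbb F_p)$ is nonempty. Then the points
\[
\big(x_{p^n}(a_1),\dots,x_{p^n}(a_k)\big),\qquad (a_1,\dots,a_k)\in V(\Z/p^n\Z),
\]
equidistribute in $X^k$ as $n\to\infty$ if and only if the following two conditions hold.
\begin{enumerate}
\item No $T_j$ is constant on $V$.
\item No relation $T_l=MT_j$, with $j\ne l$ and $M\in\PGL_2(\Q)$, holds identically on $V$.
\end{enumerate}
\end{theorem}

Remarks. The theorem applies, for instance, to the circle $T_1^2+T_2^2=1$ when $p$ is odd, and to an affine Weierstrass cubic that has good reduction and a point modulo $p$. For a singular variety, it describes the points that reduce to smooth points modulo $p$.

\begin{proof}
Assume (1) and (2), and let $d\ge1$ be the relative dimension of $V$. By Hensel's lemma, the points of $V(\Z_p)$ above a given point of $V(\mathbb F_p)$ are parameterized by power series $P_1,\dots,P_k$ converging on $\Z_p^d$. Under this parameterization, Haar measure reduces modulo $p^n$ to the uniform measure on the corresponding part of $V(\Z/p^n\Z)$. We may treat each such residue disc separately.

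A residue disc is Zariski dense in the generic fiber, and the zero set of a nonzero convergent power series has measure zero. Hence no $P_j$ is constant, and each of the countably many sets $\{P_l=MP_j\}$ is null. After a change of variables in $\mathrm{GL}_d(\Z_p)$, we may suppose that no $\partial P_j/\partial t_1$ vanishes identically. By Fubini's theorem, for almost every $(t_2,\dots,t_d)$ the functions $t_1\mapsto-P_j(t_1,\dots,t_d)$ satisfy the hypotheses of Theorem \ref{thm:analytic}, with $g_{j,n}=1$. Lemma \ref{lemma:lift} and dominated convergence now give equidistribution.

If (1) fails, one coordinate is a single point for each $n$, so there is no equidistribution. If (2) fails, there is a nonsingular integer matrix $h$ such that $(1,T_j)h$ is a multiple of $(1,T_l)$ on $V$. Then $L_q(a_j)h$ is a sublattice of $L_q(a_l)$ of index $\pm\det h$. This confines $(x_q(a_j),x_q(a_l))$ to a fixed closed subset of $X^2$ with finite fibers over $X$, and such a set has measure zero.
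\end{proof}

\subsection{Polynomials}
For polynomial curves we can allow a cofactor of any size in the modulus.

\begin{theorem}\label{thm:poly}
Let $P_1,\dots,P_k\in\Z[T]$ be nonconstant, and suppose that $P_l\notin\Q P_j+\Q$ for $j\ne l$. Let $q$ run through positive integers with a bounded number of distinct prime factors, in such a way that the power of $p$ dividing $q$ tends to infinity. Then the points
\[
\big(x_q(P_1(a)),\dots,x_q(P_k(a))\big),\qquad a\bmod q,
\]
equidistribute in $X^k$.
\end{theorem}

Remarks. The condition on the polynomials is necessary, by the last paragraph of the previous proof. By passing to subsequences, the theorem covers every sequence $q\to\infty$ whose prime factors lie in a fixed finite set.

\begin{proof}
Write $q=p^nr$ with $p\nmid r$, and let $B$ bound the number of primes dividing $r$. By the Chinese remainder theorem and Lemma \ref{lemma:lift}, our tuple has the same law as
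\begin{equation}\label{eq:crt}
\Big(\pi\big(w_r(P_j(a))\,A_n(-P_j(t))\big)\Big)_{1\le j\le k},
\end{equation}
where $a\bmod r$ and $t\in\Z_p$ are uniform and independent.

Suppose that $P_l=MP_j$ at infinitely many points, for some $j\ne l$ and $M\in G(\Q_p)$. Then this holds identically, and $M$ fixes $\infty$. So $M$ is affine, and comparing coefficients shows that it is rational, contrary to hypothesis. By the remarks after Theorem \ref{thm:analytic}, the law of \eqref{eq:crt} for fixed $a$ therefore tends to $m_X^k$, uniformly as long as the $w_r(P_j(a))$ have bounded height. It remains to show, for $P=P_j$, that the proportion of $a\bmod r$ with $\hgt(x_r(P(a)))>Y$ tends to $0$ as $Y\to\infty$, uniformly in $r$.

Let $\eta>0$. We claim there is a constant $C_\eta\ge 1$ such that, for every prime power $\ell^e$, the map $P$ is at most $C_\eta$-to-one on a subset of $\Z/\ell^e\Z$ of density at least $1-\eta$. For large $\ell$, take the residues with $P'(a)\not\equiv0\pmod\ell$ and apply Hensel's lemma. For each of the finitely many other $\ell$, remove from $\Z_\ell$ a small neighborhood of the zeros of $P'$. The rest is a finite union of balls on which $P$ multiplies distances by a constant. This proves the claim for large $e$, and it is trivial for bounded $e$.

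Combining the claim with the first part of Lemma \ref{lemma:height}, we find that the proportion in question is at most
\[
B\eta+O_B\big(C_\eta^B\,Y^{-1}\big).
\]
Letting $Y\to\infty$ and then $\eta\to0$ finishes the proof.
\end{proof}

\section{Consequences}\label{section:consequences}
In this section, the $P_j$ and $q$ are as in Theorem \ref{thm:poly}.

\subsection{Small solutions of congruences}
\begin{coro}
Fix real numbers $0<\rho_j<2^{-1/2}$. Consider the residues $a\bmod q$ such that each congruence $v\equiv P_j(a)u\pmod q$ has a solution $(u,v)\ne(0,0)$ in the square $[-\rho_j\sqrt q,\rho_j\sqrt q]^2$. Their proportion tends to $\prod_{j=1}^k 12\rho_j^2/\pi^2$.
\end{coro}
\begin{proof}
Since $2\rho_j^2<1$, a lattice of covolume $1$ has at most one pair $\pm v$ of primitive vectors in $[-\rho_j,\rho_j]^2$. By Siegel's mean value theorem \cite{Siegel}, the mean number of primitive vectors there is $4\rho_j^2/\zeta(2)$. So the lattices containing such a pair form a set of measure $12\rho_j^2/\pi^2$. Its boundary is null, and we apply Theorem \ref{thm:poly}.
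\end{proof}

\subsection{Fourier coefficients}
Let $f_j(z)=\sum_{m\ge1}\lambda_j(m)m^{(\kappa_j-1)/2}e(mz)$ be holomorphic cusp forms of weight $\kappa_j$ on $\SL_2(\Z)$. Put $V_j(x)=x^{(\kappa_j-1)/2}e^{-2\pi x}$ and
\[
S(m_1,\dots,m_k;q)=\sum_{a\bmod q}e\Big(\frac{m_1P_1(a)+\dots+m_kP_k(a)}{q}\Big).
\]

\begin{coro}
We have
\[
\sum_{m_1,\dots,m_k\ge1}S(m_1,\dots,m_k;q)\prod_{j=1}^k\lambda_j(m_j)V_j\Big(\frac{m_j}{q}\Big)=o\big(q^{1+k/2}\big).
\]
\end{coro}
\begin{proof}
The lift $F_j$ of $f_j$ to $X$ is bounded and continuous, with mean zero, and
\[
F_j(x_q(b))=q^{-\kappa_j/2}f_j\Big(\frac{b+i}{q}\Big)=q^{-1/2}\sum_{m\ge1}\lambda_j(m)V_j\Big(\frac mq\Big)e\Big(\frac{mb}{q}\Big).
\]
Apply Theorem \ref{thm:poly} to $F_1\otimes\dots\otimes F_k$.
\end{proof}

Remark. Square-root cancellation in each $m_j$-sum gives exactly $O(q^{1+k/2})$, so the saving comes from the sum over $a$.

\section{Proof of the counting lemma}\label{section:counting}
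\begin{proof}[Proof of Lemma \ref{lemma:counting}]
Call a matrix over $\Q_p$ \emph{normalized} if its determinant has absolute value $1$ or $p^{-1}$. Every element of $G(\Q_p)$ has a normalized representative, which is unique up to $\Z_p^\times$. For integers $R\ge1$ and $m\ge0$, let $\mathcal B(R,m)$ be the set of elements whose normalized representative has all entries of absolute value at most $R$, and lower-left entry of absolute value at most $p^{-m}$. This set is compact and open.

Fix $R$, a double coset $\mathcal M=\Lambda M_0\Lambda$ with $M_0\in G(\Q)$, and an open relatively compact set $\Omega\subset G(\R)$. Define the open sets
\[
\Sigma(m)=\{(\Lambda h,\Lambda h'): h'^{-1}Mh\in\Omega\times\mathcal B(R,m)\text{ for some }M\in\mathcal M\}.
\]
If $h_p'\infty=Mh_p\infty$, then $h_p'^{-1}Mh_p$ is upper triangular. So $\Sigma$ is covered by countably many sets of the form $\bigcap_m\Sigma(m)$. Let $E(n,m)$ be the set of $y\in I$ for which the pair in the lemma lies in $\Sigma(m)$. As $\Sigma(m)$ is open, it suffices to prove
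\begin{equation}\label{eq:goal}
\limsup_{n\to\infty}\meas E(n,m)\ll p^{-m/10}.
\end{equation}
From here on, implied constants may depend on all the fixed data, but not on $n$, $m$, or the integer $\nu$ introduced below.

For $M\in\mathcal M$, let $(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix})$ be a normalized representative of the $p$-component of $g_n'^{-1}Mg_n$, and put
\[
\Phi(y)=\alpha y+\beta-\phi(y)(\gamma y+\delta).
\]
For any $\nu\ge0$, direct calculation gives
\begin{equation}\label{eq:W}
A_\nu(\phi(y))^{-1}\bpm\alpha&\beta\\ \gamma&\delta\epm A_\nu(y)
=\bpm\alpha-\gamma\phi(y)&p^{-\nu}\Phi(y)\\ p^\nu\gamma&\gamma y+\delta\epm,
\end{equation}
and the right hand side is again normalized. Thus $y\in E(n,m)$ means that there is an $M\in\mathcal M$ for which the real component of $g_n'^{-1}Mg_n$ lies in $\Omega$, and
\begin{equation}\label{eq:conditions}
|\alpha-\gamma\phi(y)|\le R,\qquad|\gamma y+\delta|\le R,\qquad|\Phi(y)|\le Rp^{-n},\qquad|\gamma|\le p^{n-m}.
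\end{equation}
We then say that $M$ is a \emph{witness} for $y$. Fix an integer $J\ge0$ such that $cp^J>CR$ and $p^{-J}$ is at most the radius of $I$. We sort the witnesses by the size of $\gamma$.

First consider $|\gamma|\le p^J$. Then \eqref{eq:conditions} bounds $\delta$, $\alpha$, and $\beta$ in turn. So $M$ lies in a compact subset of $\GG$ that is independent of $n$, and by Lemma \ref{lemma:multiplicity} there are only finitely many possibilities for $M$. Fix one of them. We may choose the normalized representatives so that they converge as $n\to\infty$, and then $\Phi$ converges uniformly on $I$. The limit vanishes exactly where $g_p'\phi(y)=Mg_py$, which is a null set. Hence the measure of $\{y:|\Phi(y)|\le Rp^{-n}\}$ tends to $0$. These witnesses contribute nothing to \eqref{eq:goal}.

Now consider $|\gamma|=p^\nu$ with $J<\nu\le n-m$. We claim that each such $M$ is a witness for a set of $y$ of measure
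\begin{equation}\label{eq:sublevel}
O\big(p^{-(n+\nu)/2}\big).
\end{equation}
Let $y_0,y_1,y_2$ be distinct points of that set. The product rule for divided differences gives
\[
\Phi[y_0,y_1,y_2]=-\gamma\,\phi[y_0,y_1]-(\gamma y_2+\delta)\,\phi[y_0,y_1,y_2].
\]
By \eqref{eq:divided}, \eqref{eq:conditions}, and the choice of $J$, this has absolute value exactly $cp^\nu$. If the three points are at mutual distance at least $\rho$, then the bound on $\Phi$ in \eqref{eq:conditions} also gives $|\Phi[y_0,y_1,y_2]|\le Rp^{-n}\rho^{-2}$. Therefore $\rho^2\le Rc^{-1}p^{-n-\nu}$. So the set is covered by two balls of radius $O(p^{-(n+\nu)/2})$, which proves \eqref{eq:sublevel}.

It remains to count these witnesses. Divide $I$ into balls of radius $p^{-\nu}$, of which there are at most $p^\nu$. Fix one ball, with center $y_0$. For $y$ in this ball,
\[
A_\nu(y)=A_\nu(y_0)\uu(s),\qquad A_\nu(\phi(y))=A_\nu(\phi(y_0))\uu(s'),\qquad |s|\le1,\quad|s'|\le c .
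\]
In particular, $\hgt(\Lambda g_nA_\nu(y))$ is constant on the ball. Suppose $M$ is a witness for some $y$ in the ball, with $|\gamma|=p^\nu$. Then every entry of \eqref{eq:W} has absolute value at most $R$. It follows that
\[
\big(g_n'A_\nu(\phi(y_0))\big)^{-1}M\,\big(g_nA_\nu(y_0)\big)
\]
lies in a fixed compact subset of $\GG$. By Lemma \ref{lemma:multiplicity}, the number of such $M$ is $O(\hgt(\Lambda g_nA_\nu(y_0))^4)$.

Put $Y=p^{(n-\nu)/10}$. By Lemma \ref{lemma:height}, the balls of height greater than $Y$ have total measure $O(Y^{-1})$. By \eqref{eq:sublevel}, the points of the other balls that have a witness with $|\gamma|=p^\nu$ form a set of measure
\[
\ll p^\nu\cdot Y^4\cdot p^{-(n+\nu)/2}=Y^{-1}.
\]
Summing $p^{-(n-\nu)/10}$ over $\nu\le n-m$, we obtain \eqref{eq:goal}.
\end{proof}

\end{document}
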